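\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cB{{\cal B}}
\def\cH{{\cal H}}
\def\cK{{\cal K}}
\def\cP{{\cal P}}
\def\diam{\operatorname{diam}}
\def\htop{h_{\rm top}}

\begin{document}

\title{Entropy rigidity for $C^\infty$ area-preserving\\ surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the $C^\infty$ area-preserving diffeomorphisms of closed oriented surfaces with positive entropy for which the area is a measure of maximal entropy. No hyperbolicity is assumed. Such a diffeomorphism has finitely many saddle connections, and on their complement it is smoothly conjugate to an affine pseudo-Anosov map. Consequently there is none on the sphere, those on the torus are smoothly conjugate to linear automorphisms, and the entropy is always the logarithm of an algebraic unit. Every surface of genus at least two carries real-analytic examples. The result is a counterpart in real dynamics of the Latt\`es and Kummer rigidity theorems of Zdunik and Cantat-Dupont.

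\medskip
\noindent\textbf{MSC Class:} 37A35; 37C15; 37C40; 37D25; 37E30
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $M$ be a closed connected oriented surface, $\omega$ a smooth area form of total area one and $m$ the associated measure. Let $f$ be a $C^\infty$ diffeomorphism preserving $\omega$. The variational principle gives
$$h(f,m)\le \htop(f).$$
An invariant measure whose entropy equals $\htop(f)$ is a \emph{measure of maximal entropy} (MME). Such measures exist \cite{New89}, and if $\htop(f)>0$ only finitely many of them are ergodic \cite{BCS22}. Zang \cite{Zan25} proved the same finiteness for non-singular three-dimensional flows, by showing that the MMEs give uniformly large mass to one Pesin set. Extensions appear in \cite{BLY25,LL26,BCL26}, and the statistical consequences of this kind of uniformity are developed in \cite{BCS25}. These works count the MMEs and describe how they mix. We use them to answer, for surface diffeomorphisms, the question that Katok \cite{Kat82} raised for geodesic flows: \emph{when is the volume a MME?}

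The answer involves two notions. A \emph{saddle} is a hyperbolic periodic point $p$. Its four \emph{branches} are the components of $W^s(p)\setminus\{p\}$ and $W^u(p)\setminus\{p\}$. A \emph{saddle connection} is a curve which is both an unstable branch and a stable branch. We denote by $G(f)$ the graph whose edges are the saddle connections and whose vertices are their endpoints.

A \emph{flat surface} $(X,\cP)$ is a closed oriented surface $X$, possibly disconnected, with a finite set $\cP$ and an atlas on $X\setminus\cP$ whose transition maps have the form $z\mapsto\pm z+c$. Each point of $\cP$ is required to be a cone point of angle $k\pi$ for some integer $k\ge1$. An \emph{affine pseudo-Anosov map} with dilatation $\lambda>1$ is a homeomorphism of $(X,\cP)$ whose derivative in the flat charts is $\pm\operatorname{diag}(\lambda,\lambda^{-1})$. Its topological entropy is $\log\lambda$, and the normalized flat area is a MME \cite{FLP79}.

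\begin{theoremalph}\label{main}
Let $f$ be a $C^\infty$ area-preserving diffeomorphism of a closed connected oriented surface with $\htop(f)>0$. The following are equivalent.
\begin{enumerate}
\item $h(f,m)=\htop(f)$.
\item The graph $G(f)$ is finite, possibly empty, and there are an affine pseudo-Anosov map $\phi$ of a flat surface $(X,\cP)$ and a $C^\infty$ diffeomorphism
$$M\setminus G(f)\longrightarrow X\setminus\cP$$
which conjugates $f$ to $\phi$ and carries $\omega$ to the flat area form.
\end{enumerate}
In this case the dilatation of $\phi$ is $e^{\htop(f)}$.
\end{theoremalph}

\begin{corollaryalph}\label{cor}
Assume that $h(f,m)=\htop(f)>0$.
\begin{enumerate}
\item $M$ is not the sphere.
\item If $M$ is the torus, or if $f$ has no saddle connection, then $f$ is $C^\infty$ conjugate to a hyperbolic automorphism of $\RR^2/\ZZ^2$.
\item The number $e^{\htop(f)}$ is an algebraic unit.
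\end{enumerate}
\end{corollaryalph}

The graph in Theorem \ref{main} cannot be omitted, and no pseudo-Anosov map is excluded.

\begin{theoremalph}\label{examples}
Every affine pseudo-Anosov map of a connected flat surface with $\cP\neq\emptyset$ occurs as a component of the model in Theorem \ref{main} for some real-analytic $f$. Moreover, every closed oriented surface of genus at least two carries a real-analytic area-preserving diffeomorphism with positive entropy for which the area is Bernoulli and is the unique MME.
\end{theoremalph}

\begin{Remark}\noindent
\begin{enumerate}
\item Corollary \ref{cor} gives the strict inequality $h(f,m)<\htop(f)$ for every map of the standard family with positive topological entropy. It also gives it for the smooth area-preserving models of pseudo-Anosov maps of Gerber-Katok \cite{GK82}, which have no saddle connection.
\item The saddles of $G(f)$ are more expanding than the other periodic points. Their exponents satisfy exact relations $\sum_i 1/\lambda_i=1/\htop(f)$, see Proposition \ref{chains}.
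\item Suspending the last examples of Theorem \ref{examples} gives non-singular three-dimensional flows which are not Anosov and whose volume is the unique MME. We do not classify such flows. We also do not treat a MME which is the restriction of $m$ to a proper invariant subset.
\end{enumerate}
\end{Remark}

Let us compare with earlier work. For Anosov diffeomorphisms of the torus, Corollary \ref{cor}(2) follows from the Liv\v sic theorem and the smooth conjugacy results of de la Llave and Marco-Moriy\'on \cite{dlL87}. Katok \cite{Kat82} settled geodesic flows of negatively curved surfaces, and Foulon \cite{Fou01} contact Anosov flows in dimension three. Volume-preserving Anosov flows in dimension three are studied by De Simoi-Leguil-Vinhage-Yang \cite{DLVY20} and Gogolev \cite{Gog26}. In these settings continuous invariant foliations are available from the start. Rigidity without uniform hyperbolicity is known in holomorphic dynamics. Zdunik \cite{Zdu90} showed that a rational map with an absolutely continuous MME is a Latt\`es example. Cantat-Dupont \cite{CD20} and Filip-Tosatti \cite{FT21} proved the analogous Kummer rigidity for automorphisms of complex surfaces. To our knowledge, no classification was known for general smooth surface diffeomorphisms.

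The difficulty is that Pesin theory gives only measurable invariant structures, on leaves of uncontrolled size, and Theorem \ref{examples} shows that they can really degenerate. One has to find the set where this happens and prove that it does not spread along the dense branches that leave it. The tools we borrow are the finiteness theorem and the tail estimate of Buzzi-Crovisier-Sarig \cite{BCS22,BCS25}, Sarig's coding \cite{Sar13}, and the prime end theory of Mather \cite{Mat81}, Oliveira-Contreras \cite{OC22} and Koropecki-Le Calvez-Nassiri \cite{KLN15}. We use Yomdin's reparametrization \cite{Yom87} in its affine one-dimensional form, and separate large and small iterates of a curve, as in \cite{Bur24,Zan25}. The exclusion of zero exponents is close to an argument of \cite{DKR24}, and the final gain of derivatives follows \cite{LMM86}.

\subsection{Outline of the proof of Theorem \ref{main}}
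Write $h=\htop(f)=h(f,m)$.

\paragraph{Step 1. Normalized length.} The unstable Jacobian is measurably cohomologous to $e^h$. Typical unstable leaves therefore carry a length which $f$ multiplies by exactly $e^h$. An arc that crosses a set of stable leaves of positive area has length bounded from below.

\paragraph{Step 2. Null continua.} If arcs of normalized length tending to zero keep a definite diameter, their limit avoids all typical leaves. Such \emph{null continua} cannot cut $M$ into many pieces. We deduce that recurrence along them occurs only at saddles of $G(f)$, and that $G(f)$ is finite.

\paragraph{Step 3. Uniform size of the leaves.} Take a short unstable arc away from $G(f)$. We show that its backward iterates have a definite diameter only for a small proportion of times. By Yomdin's method, all derivatives of the normalized parametrizations then belong to $L^q_{\rm loc}(M\setminus G(f))$ for every $q<\infty$.

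\paragraph{Step 4. The flat structure.} These bounds make the measurable structure continuous, and then smooth. Each end of $M\setminus G(f)$ is a flat cone.

\section{Preliminaries}
From here to the end of Section \ref{ends} we assume
$$h(f,m)=\htop(f)=:h>0,$$
and we write $G=G(f)$. Every statement below has a time-reversed version, which we use freely. We embed $M$ in a Euclidean space and fix $L\ge2$ with $\|Df^{\pm1}\|\le L$. For a curve $\sigma:[-1,1]\to M$ we put $\|\sigma\|_r=\max_{1\le i\le r}\sup|\sigma^{(i)}|$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Pesin sets and Lyapunov exponents}
A \emph{Pesin set} is the set of points whose orbit carries an invariant splitting $E^s\oplus E^u$ such that, for $n\ge0$ and $k\in\ZZ$,
$$\|Df^n|_{E^s(f^kx)}\|,\ \|Df^{-n}|_{E^u(f^kx)}\|\le Ce^{-\chi n+\varepsilon|k|},\qquad \measuredangle\big(E^s(f^kx),E^u(f^kx)\big)\ge C^{-1}e^{-\varepsilon|k|}.$$
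Here $C$ and $0<\varepsilon\ll\chi$ are fixed. On a Pesin set the local stable and unstable manifolds have uniform size and vary continuously \cite{BP07}.

\begin{Theorem}\label{known}\noindent
\begin{enumerate}
\item The measure $m$ has finitely many ergodic components, and the Lyapunov exponents are $\pm h$ almost everywhere. There is a finite partition $M_1,\dots,M_N$ of $M$ with the following property: a measurable set whose indicator function is constant along almost every stable manifold is, modulo zero, a union of sets $M_i$.
\item There are a Pesin set $\Lambda$ and $\kappa_0>0$ such that
$$m\{x:\ f^kx\notin\Lambda\text{ for }0\le k\le n\}\le Ce^{-\kappa_0n}.$$
\end{enumerate}
\end{Theorem}
\begin{proof}
These are known results. The ergodic components of $m$ are MMEs, so they are finite in number \cite{BCS22} and absolutely continuous. Pesin's formula gives their exponents. Each is Bernoulli up to a period \cite{Pes77}, so the Pinsker algebra of $m$ is finite. This algebra is the measurable hull of the stable partition \cite[Theorem B]{LY85}. This proves (1). By \cite{BCS25}, $f$ is strongly positively recurrent, and for each ergodic MME the first entrance time to a suitable Pesin set has an exponential tail. A Pesin set containing these finitely many sets satisfies (2).
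\end{proof}

\begin{Lemma}\label{separation}
Let $Y\subset M$ be compact and disjoint from $W^s(x)$ for $m$-almost every $x$. Then $M\setminus Y$ has at most $N$ connected components.
\end{Lemma}
\begin{proof}
Stable manifolds are connected. So each component is, modulo zero, a union of sets $M_i$. Each component is open and has positive area.
\end{proof}

\begin{Lemma}\label{growth}
There is $\kappa>0$ such that
\begin{equation}\label{slow}
m\{x:\ \|Df^n_x\|\le e^{\kappa n}\}\le Ce^{-\kappa n}.
\end{equation}
Every ergodic measure of $f$ has one positive and one negative exponent. In particular all periodic points are saddles.
\end{Lemma}
\begin{proof}
Since $f$ preserves the area, $\|Df^n_y\|\ge ce^{\chi n}$ for $y\in\Lambda$. If $f^kx\in\Lambda$ for some $0\le k\le\delta n$, then
$$\|Df^n_x\|\ge cL^{-k}e^{\chi(n-k)}>e^{\chi n/2},$$
provided that $\delta$ is small and $n$ is large. Theorem \ref{known}(2) now gives \eqref{slow}.

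The two exponents of an ergodic measure add up to zero. Suppose that both vanish and take $\varepsilon<\kappa/2$. For arbitrarily large $n$, Lemma \ref{zero} gives a set of area at least $ce^{-2\varepsilon n}$ on which $\|Df^n\|\le e^{\varepsilon n}$. This contradicts \eqref{slow}.
\end{proof}

\subsection{Normalized length}
\begin{Proposition}\label{livsic}
There are measurable vector fields $e^u\in E^u$ and $e^s\in E^s$ such that, almost everywhere,
$$\omega(e^u,e^s)=1,\qquad Df\,e^u=\pm e^{h}\,e^u\circ f,\qquad Df\,e^s=\pm e^{-h}\,e^s\circ f.$$
\end{Proposition}
\begin{proof}
Let $\mu$ be an ergodic component of $m$. By \cite{Sar13}, $\mu$ lifts to an ergodic measure $\hat\mu$ on an irreducible countable Markov shift $(\Sigma,\sigma)$. The semiconjugacy $\pi:\Sigma\to M$ is H\"older, and it is finite-to-one on an invariant set that carries every invariant measure. The unstable direction lifts to a H\"older line field, so $\psi=\log\|Df|_{E^u}\|$ is a bounded H\"older function on $\Sigma$.

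The projection preserves entropy. Hence every invariant measure $\hat\nu$ on $\Sigma$ satisfies $h(\sigma,\hat\nu)\le h$ and, by Ruelle's inequality, $h(\sigma,\hat\nu)\le\int\psi\,d\hat\nu$. Both are equalities for $\hat\mu$. So $\hat\mu$ is an equilibrium measure for the two potentials $0$ and $-\psi$, whose pressures are $h$ and $0$. After the usual reduction to the one-sided shift, a bounded H\"older potential minus its pressure is cohomologous to the logarithm of the $g$-function of its equilibrium measure (\cite{BS03}, see also \cite{Sar11}). Therefore $\psi-h=v\circ\sigma-v$ for a measurable function $v$, on an invariant set of full measure.

Let $\bar v(x)$ be the minimum of $v$ over the finitely many preimages of $x$ in this set. Then $\log\|Df|_{E^u}\|-h=\bar v\circ f-\bar v$ holds $\mu$-almost everywhere. Choose $e^u$ of norm $e^{\bar v}$ and define $e^s$ by $\omega(e^u,e^s)=1$.
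\end{proof}

We recall the affine structure of the leaves \cite{BP07,BRH17}. For almost every $x$, each nonzero vector of $E^u_x$ extends uniquely to a $C^\infty$ vector field $V$ tangent to $W^u(x)$ such that
$$|Df^{-n}V(y)|\,/\,|Df^{-n}V(x)|\longrightarrow1\qquad\text{for all }y\in W^u(x).$$
We call $V$ an \emph{affine field}. Its flow parametrizes $W^u(x)$ by $\RR$, and $f$ sends affine fields to affine fields. The following properties are standard, as are their stable versions.
\begin{itemize}
\item[(A1)] The conditional measures of $m$ on unstable arcs are proportional to the flow time of an affine field.
\item[(A2)] For $x$ in a given Pesin set and $|V(x)|=1$, the flow line through $x$ has speed between $1/2$ and $2$ on a time interval of fixed size. On this interval it is uniformly bounded in $C^r$, for each $r$.
\item[(A3)] Let $V$ be a measurable choice of affine fields on a family of stable arcs. The holonomy along this family, between transverse curves, is absolutely continuous and preserves the length element $|\omega(\cdot,V)|$.
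\end{itemize}
Let us derive (A3) from Pesin's formula for the Jacobian. Take vectors $v,v'$ tangent to the two curves at points $z,z'$ of the same stable leaf. The holonomy takes the length of $v$ to the length of $v'$ exactly when $|Df^nv|/|Df^nv'|\to1$. The quantities $\omega(Df^nv,Df^nV(z))$ and $\omega(Df^nv',Df^nV(z'))$ do not depend on $n$. The ratio of the norms of $Df^nV(z)$ and $Df^nV(z')$ tends to one. So does the ratio of the sines of the two angles involved, because the images of $v,v'$ approach the unstable direction exponentially fast while the Oseledets angle is tempered. Hence the limit above equals $|\omega(v,V)|/|\omega(v',V)|$.

By (A1), a set of full measure has full length in almost every leaf. Discarding countably many sets of measure zero, we fix an invariant set $\Omega$ of full measure on which Proposition \ref{livsic} holds, with the following properties.
\begin{itemize}
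\item[(T1)] $\Omega$ is disjoint from the stable and unstable manifolds of all saddles.
\item[(T2)] If $x\in\Omega$, almost every point of $W^u(x)$ and of $W^s(x)$ belongs to $\Omega$.
\item[(T3)] If $x,y\in\Omega$ lie on the same unstable manifold, the affine fields through $e^u(x)$ and $e^u(y)$ agree up to sign. The same holds for $e^s$.
\end{itemize}
To obtain (T3), choose a compact set on which $|e^u|$ is continuous and to which every ergodic component gives measure greater than $1/2$. We may assume that the backward orbits of all points of $\Omega$ visit it with frequency greater than $1/2$. The absolute value of the ratio of the two affine fields is $\lim_n|e^u(f^{-n}y)|/|e^u(f^{-n}x)|$. Along common visits to the compact set this limit is $1$.

We call \emph{typical} the points of $\Omega$, their stable and unstable manifolds, and the compact arcs in these manifolds. By (T3), $e^u$ is defined up to sign along each typical unstable leaf, and $e^s$ along each typical stable leaf. Let $\gamma^u_x,\gamma^s_x:\RR\to M$ be the flow lines through $x\in\Omega$. Then
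$$f\big(\gamma^u_x(t)\big)=\gamma^u_{fx}(\pm e^ht),\qquad f\big(\gamma^s_x(t)\big)=\gamma^s_{fx}(\pm e^{-h}t).$$
The flow time of a typical arc $\alpha$ is its \emph{normalized length} $|\alpha|$.

\subsection{Bands}
A \emph{box} is a smoothly embedded copy of $[-1,1]^2$. A \emph{stable band} $\cB$ is a family of disjoint typical stable arcs in a box such that:
\begin{itemize}
\item each arc is a graph joining the bottom to the top and avoiding the vertical sides;
\item the normalized parametrizations form a compact family in the $C^1$ topology;
\item the union of the arcs, also denoted by $\cB$, has positive area.
\end{itemize}
An arc in the open box \emph{crosses} $\cB$ if one endpoint lies to the left of all arcs of $\cB$ and the other to the right of all of them. Unstable bands are defined in the same way. The image of a band under $f^{\pm1}$ is a band. An arc of an unstable manifold never crosses an unstable band.

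By Lusin's theorem, almost every $x$ lies in a compact set on which $y\mapsto\gamma^s_y$ is continuous for $C^1$ convergence on compact intervals. By (A1), we may assume that $x$ is a density point of this set along $W^u(x)$. Using (A3), and shrinking $\Omega$ again, we obtain:
\begin{itemize}
\item[(T4)] Every typical stable (unstable) arc is approximated from each side by stable (unstable) bands, in the $C^1$ topology of normalized parametrizations.
\end{itemize}

\begin{Lemma}\label{crossing}
For each stable band $\cB$ there is $\beta>0$ such that every typical unstable arc $\alpha$ crossing $\cB$ meets $\cB$ in a set of normalized length at least $\beta$. In particular $\alpha$ contains a typical point at which $|e^u|\ge c$, where $c$ depends only on $\cB$.

Moreover, $|\omega(e^u,e^s)|=1$ at every transverse intersection of two typical leaves.
\end{Lemma}
\begin{proof}
By (A3), $|\omega(\cdot,e^s)|$ defines a measure on the set of arcs of $\cB$. Its total mass $\beta$ is positive, because $\cB$ has positive area.

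In the coordinates of the box, consider the translates $\alpha+v$ for small $v\in\RR^2$. They all cross $\cB$. By Sard's theorem, a given arc of $\cB$ is transverse to $\alpha+v$ for almost every $v$. By Fubini's theorem, for almost every $v$, almost every arc of $\cB$ meets $\alpha+v$ transversally. For these $v$, (A3) gives
$$\int_{(\alpha+v)\cap\cB}|\omega(\cdot,e^s)|\ge\beta .$$
The set $\cB$ is compact and $\pm e^s$ is continuous on it, so the left side is upper semicontinuous in $v$. The inequality therefore holds for $v=0$. At almost every point of $\alpha\cap\cB$ we have $|\omega(e^u,e^s)|=1$, by (T2) and (T3). This proves the first assertion. The second follows because $e^s$ is bounded on $\cB$.

Finally let two typical leaves meet transversally at $z$. Arbitrarily short unstable arcs through $z$ cross the stable bands given by (T4). They meet these bands at typical points, where $|\omega(e^u,e^s)|=1$. The equality passes to the limit.
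\end{proof}

\begin{Lemma}\label{onPesin}
There is $\delta>0$ such that, for each $r$, the norms $\|\gamma^u_x(\delta\,\cdot)\|_r$ are uniformly bounded for $x\in\Lambda\cap\Omega$.
\end{Lemma}
\begin{proof}
Cover $\Lambda\cap\Omega$ by finitely many small subsets and choose a point $y$ in each. For $x$ in the same subset, $W^u_{\rm loc}(x)$ meets $W^s_{\rm loc}(y)$ with an angle bounded from below. At the intersection $|e^s|\ge c$, so $|e^u|\le C$ by Lemma \ref{crossing}. By (A2), $|e^u(x)|\le C$, and the lemma follows from (A2) again.
\end{proof}

\section{Null continua}
A \emph{null continuum} is a compact connected subset of $M$ with more than one point which is disjoint from all typical leaves. The image of a null continuum under $f^{\pm1}$ is null. By (T1), the closure of a saddle connection is null. The main result of this section is a converse.

\begin{Theorem}\label{nullthm}\noindent
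\begin{enumerate}
\item A periodic point that lies on a null continuum is a vertex of $G$.
\item An unstable branch which is not a saddle connection contains an arc crossing a stable band.
\end{enumerate}
\end{Theorem}

\subsection{Limits and recurrence}
\begin{Lemma}\label{rectangle}
Let $z$ lie on a typical leaf. There is an arbitrarily small rectangle $R$ bounded by typical arcs, with a neighborhood $R'\subset R$ of $z$ and two stable bands, such that every arc of an unstable manifold going from $R'$ to the complement of $R$ has a subarc crossing one of these bands.
\end{Lemma}
\begin{proof}
Choose typical points $z_\pm$ on the leaf, close to $z$ and on either side of it.

If the leaf is stable, take the unstable sides of $R$ in $W^u(z_\pm)$. By (T4), choose on each side of the leaf, very close to it, a stable band and a typical stable arc beyond this band. These two arcs are the stable sides.

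If the leaf is unstable, take the stable sides in $W^s(z_\pm)$, with a stable band between each of them and $z$. Take as unstable sides two typical unstable arcs very close to the leaf, one on each side.

In both cases let $R'$ be a small neighborhood of $z$ between the bands. An arc of an unstable manifold coming from the interior of $R$ cannot leave through an unstable side. So it reaches a stable side, and crosses a band on the way.
\end{proof}

\begin{Lemma}\label{limits}
Let $C_j\to C$ in the Hausdorff topology. Suppose that the $C_j$ are null continua, or that they are typical unstable arcs with $|C_j|\to0$. Then $C$ is a point or a null continuum.
\end{Lemma}
\begin{proof}
Suppose that $C$ meets a typical leaf at $z$, and take $R,R'$ as in Lemma \ref{rectangle}. For large $j$, $C_j$ meets $R'$. A null continuum cannot meet $\partial R$. By Lemma \ref{crossing}, a sufficiently short typical arc cannot cross either band. So $C_j\subset R$ and $C\subset R$. Since $R$ is arbitrarily small, $C=\{z\}$.
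\end{proof}

\begin{Lemma}\label{nonatomic}
If $\nu$ is a non-atomic ergodic measure, then $\nu$-almost every point lies on no null continuum.
\end{Lemma}
\begin{proof}
By Lemma \ref{growth}, $\nu$ is hyperbolic. Fix a Pesin set $\Lambda_\nu$ of positive $\nu$-measure, and let $\Lambda'$ be the support of $\nu|_{\Lambda_\nu}$. Almost every point $z$ has Pesin charts along its orbit, and its forward and backward visits to $\Lambda_\nu$ accumulate on every point of $\Lambda'$. Suppose that such a point lies on a null continuum. Take a small null subcontinuum $C_0\ni z$ inside the chart at $z$. It cannot lie in both local invariant manifolds of $z$. Reversing time if necessary, assume $C_0\not\subset W^s_{\rm loc}(z)$.

Let $C_n$ be the component through $f^nz$ of the intersection of $f(C_{n-1})$ with the chart at $f^nz$. If no part were ever cut off, $C_0$ would lie in $W^s_{\rm loc}(z)$. So $C_n$ reaches, at some time, one of the two sides of the chart transverse to the unstable direction. Since that direction is expanded, the same holds at all later times. The points of $C_n$ have stayed in the charts for $n$ backward steps, so they lie exponentially close to $W^u_{\rm loc}(f^nz)$.

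Pass to the limit along visits to $\Lambda_\nu$ and use Lemma \ref{limits}. We find that every $y\in\Lambda'$ is an endpoint of a null arc in $W^u_{\rm loc}(y)$ of uniform size.

Take a very small subset of $\Lambda'$ of positive measure. In suitable coordinates its local unstable manifolds are nearly horizontal, its local stable manifolds are nearly vertical, and we may assume that all the null arcs point to the right. A single local stable or unstable manifold has $\nu$-measure zero: its forward or backward iterates shrink to points, and $\nu$ has no atom. So for any $n$ we can choose $2n$ points in this subset with distinct local stable manifolds and distinct local unstable manifolds. Order them from left to right by their stable manifolds.

Let $Y$ be the union of the null arcs of the first $n$ points and the compact local stable manifolds of the last $n$ points. These arcs form a grid, so $M\setminus Y$ has at least $(n-1)^2$ components. But $Y$ is disjoint from $W^s(x)$ for $m$-almost every $x$, since finitely many stable manifolds have zero area. For large $n$ this contradicts Lemma \ref{separation}.
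\end{proof}

\subsection{Invariant continua: proof of Theorem \ref{nullthm}}
Let $Z\subset M$ be a continuum with more than one point. Each component $V$ of $M\setminus Z$ has finitely many ends. The \emph{impression} of an end is the intersection of the closures in $M$ of its neighborhoods in $V$. It is a continuum with more than one point, and $\partial V$ is the union of the impressions of the ends. We use the following result.

\begin{Theorem}[\cite{Mat81,OC22,KLN15}]\label{primeends}
Let $g$ be an orientation- and area-preserving diffeomorphism of $M$ whose periodic points are all hyperbolic. Let $Z$ be an invariant continuum with more than one point, and let $I$ be the impression of a $g$-invariant end of a component of $M\setminus Z$. If $I$ contains a periodic point, then $I$ is a finite union of saddles and saddle connections.
\end{Theorem}

This statement combines two results on the prime end rotation number of the end. Suppose that this number is irrational. By Koropecki-Le Calvez-Nassiri \cite{KLN15}, either $I$ contains no periodic point, or $I$ is a cellular continuum whose only periodic point is a fixed point. In the second case there is no periodic prime end, so the fixed point has index one for $g^2$ and cannot be a saddle. Hence the rotation number is rational, and an iterate of $g$ has a fixed prime end. When there is a fixed prime end and all fixed points in $I$ are non-degenerate, $I$ is a finite union of saddles and connections. This is due to Mather \cite{Mat81}; see Oliveira-Contreras \cite{OC22} for this formulation.

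\begin{proof}[Proof of Theorem \ref{nullthm}]
Let $C$ be a null continuum containing a point $p$ of period $q$, and let $Z$ be the closure of $\bigcup_{n\in\ZZ}f^{nq}(C)$. By Lemma \ref{limits}, $Z$ is null. It has zero area, and by Lemma \ref{separation} its complement has finitely many components. So $Z$ is the union of finitely many impressions. Each is a null continuum invariant under an iterate of $f$. It carries an invariant measure of this iterate, so it contains a periodic point by Lemma \ref{nonatomic}. By Theorem \ref{primeends}, $Z$ is a finite union of saddles and connections. Since $Z$ is connected and is not a point, $p$ is a vertex of $G$. This proves (1).

Let $\Gamma$ be an unstable branch of a saddle $p$. If $\Gamma$ meets no typical leaf, apply the above to a compact arc of $\Gamma\cup\{p\}$ containing $p$. Then $\Gamma$ is contained in a finite union of saddles and connections, so it is one of these connections. Otherwise $\Gamma$ meets a typical leaf, and Lemma \ref{rectangle} gives (2).
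\end{proof}

\section{Passing along saddle connections}
The four branches of a saddle have the same period. A connection is a branch of both of its endpoints, and each iterate of $f$ has finitely many fixed points. Hence every connected component of the graph $G$ is finite. When working near one component we replace $f$ by an iterate fixing all its vertices and their branches. This does not change $G$ or the typical leaves and their normalized length, and it multiplies $h$ and all exponents by the same integer.

\subsection{Coordinates along a chain}
The local invariant manifolds of a saddle cut a neighborhood into four open \emph{sectors}. Each is bounded by one stable and one unstable branch. Suppose that the unstable branch of a sector $Q$ is a connection ending at $p'$. The \emph{successor} of $Q$ is the sector of $p'$ that lies along this connection on the same side as $Q$. A sector has at most one successor and at most one predecessor. So the sectors of the vertices of $G$ are arranged in \emph{cycles} and in maximal finite sequences, which we call \emph{chains}.

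Consider sectors $Q_1,\dots,Q_k$, each the successor of the previous one, with repetitions allowed. Let $p_i$ be the saddle of $Q_i$ and $\lambda_i>0$ its exponent. Let $\Gamma^s$ be the stable branch of $Q_1$ and $\Gamma^u$ the unstable branch of $Q_k$. Put
$$\tau=\sum_{i=1}^k\frac1{\lambda_i}.$$

\begin{Lemma}\label{model}
There are a half-plane $\cH=\{(t_0,w):w\ge w_*\}$, a local diffeomorphism $\Theta:\cH\to M$ and smooth functions $t_1,\dots,t_k,w'$ on $\cH$ with the following properties, where $T(t_0,w)=(t_0+1,w)$.
\begin{enumerate}
\item $\Theta\circ T=f\circ\Theta$, $\ t_i\circ T=t_i+1$, $\ w'\circ T=w'$, and
$$w'=w+O(1),\qquad t_i=t_{i-1}-w/\lambda_i+O(1).$$
In particular $t_k=t_0-\tau w+O(1)$.
\item In the coordinates $(t_0,e^{-w})$, the map $\Theta$ extends to a local diffeomorphism up to the line $e^{-w}=0$, and this line parametrizes $\Gamma^s$. The same holds for $(t_k,e^{-w'})$ and $\Gamma^u$. If $0<i<k$, $t_i$ is bounded and $w\to\infty$, then $\Theta$ accumulates only on the connection from $p_i$ to $p_{i+1}$.
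\item If $t_{i-1}\to+\infty$ and $t_i\to-\infty$, then $\Theta\to p_i$. Every sequence in $Q_i$ converging to $p_i$ has a lift of this kind.
\item If $|t_0|\le B$ and $|t_k+n|\le B$ at a point of $\cH$, then $\|Df^n\|\le C_Be^{w}$ at its image.
\end{enumerate}
\end{Lemma}
\begin{proof}
By the area-preserving version of Sternberg's theorem \cite{BLW96}, there are smooth coordinates near $p_i$ in which $Q_i=\{x,y>0\}$ and
$$f(x,y)=\big(xe^{\ell(xy)},\,ye^{-\ell(xy)}\big),\qquad\ell(0)=\lambda_i.$$
On $Q_i$ put
$$w_i=-\log(xy),\qquad t_i=\frac{\log x}{\ell(xy)},\qquad t_i^-=-\frac{\log y}{\ell(xy)}=t_i+\frac{w_i}{\ell(e^{-w_i})}.$$
The map $f$ preserves $w_i$ and adds $1$ to $t_i$ and $t_i^-$. Extending by the dynamics gives an equivariant local diffeomorphism from a half-plane $\{w_i\ge{\rm const}\}$ to $M$. The coordinates $(t_i,e^{-w_i})$ extend smoothly to the unstable branch of $Q_i$, and $(t_i^-,e^{-w_i})$ to its stable branch. The change from $(t_i^-,w_i)$ to $(t_i,w_i)$ has bounded derivative, and $t_i=t_i^--w_i/\lambda_i+O(1)$.

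Along the connection from $p_i$ to $p_{i+1}$, the change from $(t_i,e^{-w_i})$ to $(t_{i+1}^-,e^{-w_{i+1}})$ is smooth up to the boundary and commutes with the unit translation. Hence $t_{i+1}^--t_i$ and $w_{i+1}-w_i$ are bounded functions of $(t_i,w_i)$ with bounded derivatives. Identify the half-planes by these changes of coordinates, and set $t_0=t_1^-$, $w=w_1$, $w'=w_k$. Properties (1)--(3) follow from the formulas.

For (4), write $Df^n=D\Theta\circ DT^n\circ D\Theta^{-1}$. At the starting point, $D\Theta^{-1}$ has norm $O(e^w)$ in the coordinates $(t_0,w)$. The change to $(t_k,w')$ has bounded derivative. At the end point, $D\Theta$ is bounded in the coordinates $(t_k,w')$.
\end{proof}

Suppose that the sequence is a chain. Then $\Gamma^u$ and $\Gamma^s$ are not connections. By Theorem \ref{nullthm}(2), $\Gamma^u$ crosses a stable band, and so it crosses all the iterates of this band. Likewise $\Gamma^s$ crosses an unstable band and its iterates. By Lemma \ref{model}(2), there is a constant $A_0$ with the following property.
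\begin{itemize}
\item[($*$)] Fix $B$, and consider an arc of $\cH$ on which $w$ is large enough. If $|t_k|\le B$ on this arc and $t_k$ varies by at least $A_0$, its image has a subarc crossing a stable band, taken from a finite list depending only on $B$. If $|t_0|\le B$ and $t_0$ varies by at least $A_0$, its image has a subarc crossing an unstable band.
\end{itemize}

\subsection{Finiteness of the graph}
\begin{Proposition}\label{chains}
There are no cycles of sectors. Every chain satisfies $\sum_{i=1}^k1/\lambda_i=1/h$.
\end{Proposition}
\begin{proof}
If there is a cycle, go around it so many times that $\kappa\tau>1$, with $\kappa$ from Lemma \ref{growth}. For large $W$ let $n=\lfloor\tau W\rfloor$. The image of $\{0\le t_0\le1,\ W\le w\le W+1\}$ has area at least $ce^{-W}$. On it, $\|Df^n\|\le Ce^W\le e^{\kappa n}$ by Lemma \ref{model}(4). This contradicts \eqref{slow}.

Now consider a chain. Choose an arc $\{a\le t_0\le b\}$ of $\Gamma^s$ crossing an unstable band $\cB$. For small $H$, let $R$ be the image of the rectangle $\{a\le t_0\le b,\ 0\le e^{-w}\le H\}$. Every leaf of $\cB$ separates the sides $t_0=a$ and $t_0=b$ of $R$, so it contains an arc in $R$ joining the other two sides.

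Fix a large constant $A$. For large $n$, every leaf of $\cB$ therefore contains an arc $\alpha\subset R$ on which the range of $w$ is $[n/\tau-A,\,n/\tau+A]$. On the image of its lift by $T^n$, the function $t_k$ is bounded and varies by at least $A_0$. By ($*$) and Lemma \ref{crossing}, the arc $f^n\alpha$ contains a typical point where $|e^u|\ge c$, and $|f^n\alpha|\ge\beta$. Here $c$ and $\beta$ do not depend on $n$ or on the leaf.

The field $e^u$ is bounded on $\cB$. So the first property and Lemma \ref{model}(4) give
$$c\le Ce^{-nh}e^{n/\tau},$$
and hence $h\le1/\tau$. The second property says that $|\alpha|\ge\beta e^{-nh}$. By (A1), the set $R\cap\{w\ge n/\tau-A\}$ then has area at least $ce^{-nh}$. Its area is at most $Ce^{-n/\tau}$, so $1/\tau\le h$.
\end{proof}

\begin{Theorem}\label{finite}
The graph $G$ is finite, and every vertex has degree at least two.
\end{Theorem}
\begin{proof}
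Suppose that exactly one branch of a vertex $p$ is a connection. A sector of $p$ not adjacent to this branch is a chain by itself, so the exponent of $p$ equals $h$. A sector adjacent to it belongs to a chain with at least two terms, so the exponent of $p$ is larger than $h$. This is a contradiction.

Thus every component of $G$ is a finite graph containing a loop. If $M$ has genus $g$, the complement of the union of $n$ components has at least $n-2g$ connected components. This union avoids the typical leaves, so $n\le N+2g$ by Lemma \ref{separation}.
\end{proof}

\subsection{Short arcs near a vertex}
An arc of tiny normalized length may have a definite diameter while it travels along a connection. The next lemma limits this phenomenon for arcs which are still short when they have moved away from $G$.

\begin{Lemma}\label{nearvertex}
Let $K\subset M\setminus G$ be compact and let $p$ be a vertex of $G$. Let $\alpha_j$ be typical unstable arcs, $z_j\in\alpha_j$ typical points and $k_j\ge0$ integers such that
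$$z_j\to p,\qquad f^{k_j}z_j\in K,\qquad|f^{k_j}\alpha_j|\to0.$$
Then $\diam\alpha_j\to0$.
\end{Lemma}
\begin{proof}
Enlarging $K$ by finitely many iterates, we may pass to an iterate of $f$ that fixes all branches of all vertices. By (T1), after taking a subsequence, the points $z_j$ lie in one sector $Q_i$ of a chain $Q_1,\dots,Q_k$. Lift them to points $\hat z_j\in\cH$ with $t_{i-1}\to+\infty$ and $t_i\to-\infty$. Then $w\to\infty$.

Fix $B$ so large that the piece $\{t_k\le-B\}$ of $\Gamma^u$ misses $K$. Consider the points $f^nz_j$ with $n\ge0$ and $t_k(\hat z_j)+n\le-B$. By Lemma \ref{model}, as $j\to\infty$ they accumulate only on $G$ and on this piece of $\Gamma^u$. Hence, for large $j$,
\begin{equation}\label{afterexit}
t_k(\hat z_j)+k_j>-B.
\end{equation}

We claim that, for a large constant $A$ and all large $j$, the arc $\alpha_j$ lifts into the ball of radius $A$ around $\hat z_j$. Otherwise a subarc of $\alpha_j$ lifts to an arc in this ball joining its center to its boundary. Since $t_k=t_0-\tau w+O(1)$, if $A$ is large then $t_0$ or $t_k$ varies by at least $A_0$ on this arc.

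Suppose that $t_0$ does. Translate by a power of $T$ so that $t_0$ is bounded. By ($*$), an iterate of $\alpha_j$ has a subarc crossing an unstable band, which is impossible.

Suppose that $t_k$ does. Translate by $T^n$, where $n$ satisfies $-B-1\le t_k(\hat z_j)+n<-B$. By \eqref{afterexit}, $n\le k_j$, so $|f^n\alpha_j|\le|f^{k_j}\alpha_j|\to0$. By ($*$), $f^n\alpha_j$ has a subarc crossing one of finitely many stable bands. This contradicts Lemma \ref{crossing} and proves the claim.

It follows that $t_{i-1}\to+\infty$ and $t_i\to-\infty$ uniformly on the lift of $\alpha_j$. By Lemma \ref{model}(3), $\alpha_j$ converges to $p$.
\end{proof}

\section{Uniform size of the normalized leaves}
For $x\in\Omega$ and $r\ge2$ define
$$\cK_r(x)=\inf\big\{R\ge1:\ \|\gamma^u_x(\cdot/R)\|_r\le1\ \text{ and }\ \|\gamma^s_x(\cdot/R)\|_r\le1\big\}.$$
This is a measurable function, and it is non-decreasing in $r$.

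\begin{Theorem}\label{moments}
For all $r\ge2$ and $q<\infty$, the function $\cK_r$ belongs to $L^q_{\rm loc}(M\setminus G)$.
\end{Theorem}

Theorem \ref{moments} is a consequence of the following proposition.

\begin{Proposition}\label{density}
Let $K\subset M\setminus G$ be compact and let $\delta,\theta>0$. There are $\beta>0$ and $n_0$ such that, for all $x\in K\cap\Omega$ and $n\ge n_0$,
$$\#\big\{0\le k<n:\ \diam f^{-k}\big(\gamma^u_x([-\beta,\beta])\big)\ge\delta\big\}\le\theta n.$$
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{moments} assuming Proposition \ref{density}]
By symmetry it suffices to treat $\gamma^u$. Fix a compact set $K\subset M\setminus G$ and $\eta>0$. Increase $r$ so that $\log L\le\eta r$. Let $C_r$ be the constant of Lemma \ref{reparam}, and choose $p$ with $\log(4C_r)\le\eta pr$. Let $\varepsilon\le1$ be given by that lemma. Its two contraction factors satisfy
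$$(2L^p)^{-1}\ge L^{-2p},\qquad(4C_rL^p)^{-1/r}\ge e^{-2\eta p}.$$
Take $\beta$ from Proposition \ref{density}, with $\delta=\varepsilon/(2C_r)$ and $\theta=\eta/(p\log L)$.

Let $n$ be large. Suppose that $x\in K\cap\Omega$ and that $f^{-k}x\in\Lambda$ for some $k\in[n,2n]$. Choose $l$ with $k\le lp<k+p$, and set
$$\sigma_i(t)=f^{-(l-i)p}\big(\gamma^u_x(\beta t)\big),\qquad0\le i\le l.$$
The curve $\sigma_0$ is the image of $t\mapsto\gamma^u_{f^{-k}x}(\pm\beta e^{-kh}t)$ under a bounded iterate of $f$. So $\|\sigma_0\|_r\le\varepsilon$ for large $n$, by Lemma \ref{onPesin}.

Apply Lemma \ref{reparam} successively for $i=1,\dots,l$, each time to the restricted curve obtained at the previous step. Use the second factor if $\diam\sigma_i<\delta$, and the first one otherwise. The first factor is used at most $\theta lp$ times. We obtain $\|\sigma_l(a\,\cdot)\|_r\le\varepsilon$ with
$$a\ge e^{-2\eta pl}L^{-2p\theta lp}=e^{-4\eta lp}.$$
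Hence $\|\gamma^u_x(e^{-9\eta n}\cdot)\|_r\le1$ for large $n$.

By Theorem \ref{known}(2), the points with no visit to $\Lambda$ at times $-2n,\dots,-n$ have measure at most $Ce^{-\kappa_0n}$. Together with the stable version, this gives
$$m\{x\in K:\ \cK_r(x)>e^{9\eta n}\}\le Ce^{-\kappa_0n}\qquad\text{for all large }n.$$
Thus $\cK_r\in L^q(K)$ for $q<\kappa_0/(9\eta)$. The number $\kappa_0$ does not depend on $\eta$ or $r$, and $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
Suppose the proposition fails. There are $x_j\in K\cap\Omega$, $\beta_j\to0$ and $n_j\to\infty$ for which the arcs $\alpha_j=\gamma^u_{x_j}([-\beta_j,\beta_j])$ violate the inequality. Consider the compact space of pairs $(z,C)$, where $C$ is a compact connected subset of $M$ and $z\in C$. The map $f$ acts on it by a homeomorphism. Let $\Pi$ be an accumulation point of the measures
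$$\frac1{n_j}\sum_{k=0}^{n_j-1}\delta_{(f^{-k}x_j,\,f^{-k}\alpha_j)}.$$
It is invariant, and it gives mass at least $\theta$ to the closed set $\{\diam C\ge\delta\}$.

Every pair $(z,C)$ in the support of $\Pi$ is a limit, along a subsequence, of pairs $(f^{-k_j}x_j,f^{-k_j}\alpha_j)$ with $k_j\ge0$. These arcs have normalized length at most $2\beta_j$. By Lemma \ref{limits}, $C$ is a point or a null continuum.

The set $E$ of points lying on a null continuum of diameter at least $\delta$ is closed, again by Lemma \ref{limits}. By Lemma \ref{nonatomic}, every non-atomic ergodic measure gives it zero mass. Apply the ergodic decomposition to the first marginal of $\Pi$. We see that $z$ is periodic for $\Pi$-almost every pair with $\diam C\ge\delta$.

So the support of $\Pi$ contains a pair $(p,C)$ with $p$ periodic and $C$ null. By Theorem \ref{nullthm}(1), $p$ is a vertex of $G$. We have $f^{-k_j}x_j\to p$ and $f^{-k_j}\alpha_j\to C$, while $x_j\in K$ and $|\alpha_j|\to0$. Lemma \ref{nearvertex} forces $C=\{p\}$, a contradiction.
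\end{proof}

\section{The flat structure}
\subsection{Smoothness away from the graph}
\begin{Lemma}\label{continuity}
On $M\setminus G$, the fields $\pm e^u$ and $\pm e^s$ agree almost everywhere with continuous fields defined up to sign.
\end{Lemma}
\begin{proof}
Work in a small disc of $M\setminus G$, in coordinates where $\omega$ is standard. Let $x,y$ be typical points of a smaller disc. Put $d=|x-y|$ and $R=\cK_2(x)+\cK_2(y)$. In this proof, $A\lesssim B$ and $A=O(B)$ mean $|A|\le CR^CB$.

The four normalized curves through $x$ and $y$ have first and second derivatives $\lesssim1$ on time intervals of size $\gtrsim1$. Since $\omega(e^u,e^s)=1$, their speeds at $x$ and $y$ are $\gtrsim1$, and so is the angle between $e^u$ and $e^s$. We claim that
\begin{equation}\label{hajlasz}
\min_\pm|e^u(y)\pm e^u(x)|\lesssim d^{1/2}.
\end{equation}
This is trivial unless $d$ is smaller than a large negative power of $CR$, which we now assume. Write $e^u(y)=a\,e^u(x)+b\,e^s(x)$.

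Near $x$, the curve $\gamma^u_x$ is a graph over the direction $e^u(x)$. The signed height of $\gamma^u_y(t)$ above this graph, measured along $e^s(x)$, is $bt+O(d+t^2)$. It cannot change sign, because unstable leaves do not cross. Taking $t=\pm d^{1/2}$ gives $|b|\lesssim d^{1/2}$.

In particular $|a|\gtrsim1$. So $\gamma^u_y$ meets $\gamma^s_x$ transversally, at parameters $O(d)$. Applying Lemma \ref{crossing} at the intersection, we get
$$|a|=|\omega(e^u(y),e^s(x))|=1+O(d).$$
This proves \eqref{hajlasz}.

For the tensor $F=e^u\otimes e^u$ we deduce
$$|F(x)-F(y)|\le\big(\rho(x)+\rho(y)\big)\,|x-y|^{1/2},\qquad\rho=C\cK_2^{\,C}.$$
By Theorem \ref{moments}, $\rho\in L^8$. By H\"older's inequality, the mean oscillation of $F$ on a disc of radius $t$ is at most $Ct^{1/2-2/8}$. Campanato's theorem \cite{Cam63} shows that $F$ has a H\"older continuous representative. The same holds for $e^s\otimes e^s$. The relation $|\omega(e^u,e^s)|=1$ persists by continuity, so neither tensor vanishes, and both have continuous local square roots.
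\end{proof}

\begin{Proposition}\label{flat}
The surface $M\setminus G$ has a $C^\infty$ atlas of charts $(u,s)$ with $\omega=du\wedge ds$ and transition maps $z\mapsto\pm z+c$. In these charts $Df=\pm\operatorname{diag}(e^h,e^{-h})$. Almost every horizontal or vertical segment is a typical unstable or stable arc, respectively.
\end{Proposition}
\begin{proof}
Locally choose continuous representatives $e^u,e^s$ with $\omega(e^u,e^s)=1$. By (A1), almost every typical leaf is an integral curve of the corresponding field, with its normalized parametrization.

Take a small box in which $e^s$ is nearly vertical, and a smooth function $\varphi$ supported near its center. Almost every point of the support lies on a typical stable arc going from the bottom to the top. By (A1), the conditional measure on such an arc is proportional to the flow time. Hence $\int d\varphi(e^s)\,dm=0$. So the continuous form $\omega(\cdot,e^s)$ is closed in the sense of distributions, and locally it equals $du$ for a $C^1$ function $u$. In the same way $\omega(e^u,\cdot)=ds$.

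We have $du\wedge ds=\omega$, so $(u,s)$ is a $C^1$ chart. Its inverse $\Psi$ satisfies $\partial_u\Psi=e^u$ and $\partial_s\Psi=e^s$. On almost every horizontal segment, $\Psi$ is the normalized parametrization of a typical unstable arc. It is smooth there, and $|\partial_u^r\Psi|\le(\cK_r\circ\Psi)^r$ almost everywhere. By Theorem \ref{moments}, the distributional derivative $\partial_u^r\Psi$ belongs to $L^2_{\rm loc}$ for every $r$. The same holds for $\partial_s^r\Psi$.

Multiply $\Psi$ by a cutoff function and use the inequality $|\xi|^r\le C(|\xi_1|^r+|\xi_2|^r)$ on the Fourier side. We find that $\Psi\in H^r_{\rm loc}$ for every $r$. So $\Psi$ is $C^\infty$.

The pair $(e^u,e^s)$ is defined up to a common sign, which gives the transition maps. The formula for $Df$ follows from Proposition \ref{livsic} by continuity.
\end{proof}

\subsection{The ends: proof of Theorem \ref{main}}\label{ends}
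\begin{Proposition}\label{cones}
Each end of $M\setminus G$ has a neighborhood isometric to a punctured flat cone of angle $k\pi$, for some integer $k\ge1$.
\end{Proposition}
\begin{proof}
Pass to an iterate fixing all branches of all vertices, and consider a chain with its model $\Theta:\cH\to M$. The branches $\Gamma^s$ and $\Gamma^u$ are disjoint from $G$. Increasing $w_*$, we may assume that $\Theta(\cH)$ misses $G$: this holds on a fundamental strip next to $\Gamma^s$, and $G$ is invariant.

Pull back the flat structure to $\cH$. Since $\cH$ is simply connected, there is a developing map $D=(u,s):\cH\to\RR^2$. It satisfies $D\circ T=A\circ D$, where $A$ is affine with linear part $\pm\operatorname{diag}(e^h,e^{-h})$. After a translation, $A$ is linear.

The branch $\Gamma^s$ meets no typical stable leaf, so it is vertical in the flat charts. By Lemma \ref{model}(2), $D$ extends as a local diffeomorphism to the boundary line parametrizing $\Gamma^s$. It maps this line injectively and equivariantly into a vertical line. The image is an $A$-invariant open interval without fixed point. So it is one half of the $s$-axis, and the sign in $A$ is $+$. Changing signs of coordinates, we assume that this half is $s>0$ and that $u>0$ on the side of $\cH$.

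Take the quotients by $T$ and by $A$. Then $D$ induces a local diffeomorphism from the half-cylinder with coordinates $(t_0\bmod1,\,e^{-w})$ to the half-cylinder with coordinates $(\log s\bmod h,\,us)$, near the boundary circles. It restricts to a diffeomorphism between these circles, so it is a diffeomorphism between neighborhoods of them. For large $w_*$ it follows that $D$ maps $\cH$ diffeomorphically onto a subset of the open positive quadrant containing $\{u,s>0,\ us<c\}$, and that $\log s=-ht_0+O(1)$.

The same argument applies to $\Gamma^u$. It corresponds to the positive $u$-axis, and $\log u=ht_k+O(1)$. Thus small flat squares $\{0<u,s<\rho\}$ correspond, up to bounded changes of $B$, to the regions $\{t_0\ge B,\ t_k\le-B\}$ with $B$ large. By the construction of $\Theta$, such a region maps injectively onto a thin one-sided neighborhood of the part of $G$ that follows the chain. Its two flat sides on the axes are initial segments of $\Gamma^s$ and $\Gamma^u$.

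Now go around an end of $M\setminus G$. There are no cycles of sectors, so we meet finitely many chains. They are separated by branches which are not connections, alternately stable and unstable. The corresponding flat quadrants, an even number of them, are glued isometrically along these branches. They form a punctured cone whose angle is a positive multiple of $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). The graph $G$ is finite by Theorem \ref{finite}. Add one point to each end of $M\setminus G$. By Propositions \ref{flat} and \ref{cones}, this gives a flat surface $(X,\cP)$, and $f$ extends to an affine pseudo-Anosov map of it with dilatation $e^h$. This is (2).

Assume (2), and let $\lambda$ be the dilatation. The invariant measures carried by $G(f)$ are carried by its vertices and have zero entropy. The other ergodic measures correspond to ergodic measures of $\phi$. Hence $\htop(f)=\log\lambda$. The measure $m$ corresponds to the flat area, whose entropy is $\log\lambda$.
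\end{proof}

\subsection{Proofs of Corollary \ref{cor} and Theorem \ref{examples}}
\begin{proof}[Proof of Corollary \ref{cor}]
Let $k_p\pi$ be the cone angle at $p\in\cP$. The Gauss-Bonnet formula gives $\chi(X)=\sum_p(1-k_p/2)$. Therefore
$$\chi(M)=\chi(G)+\chi(X)-\#\cP=\chi(G)-\frac12\sum_{p\in\cP}k_p.$$
Every vertex of $G$ has degree at least two, so $\chi(G)\le0$. If $G\ne\emptyset$, then $\cP\neq\emptyset$ and $\chi(M)<0$.

If $G=\emptyset$, then $M$ is a closed oriented flat surface without cone points, that is, a quotient of $\RR^2$ by a lattice. The map $f$ is affine with hyperbolic linear part, so it has a fixed point and is conjugate to this linear part. This proves (1) and (2).

An iterate $\phi^q$ preserves each component of $X$. Its dilatation $e^{qh}$ is an eigenvalue, up to sign, of the automorphism induced on the integral first homology of the branched cover that orients the horizontal foliation \cite{FLP79}. So $e^{qh}$ is an algebraic unit, and so is $e^h$.
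\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
We use the classical blow-up in area-preserving polar coordinates. Let $\phi$ have dilatation $\lambda$. At each point of $\cP$ take polar coordinates $(r,\theta)$, with $\theta=0$ on a horizontal ray, and put $\rho=r^2/2$. The area form is $d\rho\wedge d\theta$. Between these coordinates at $p$ and at $\phi(p)$,
\begin{equation}\label{blowup}
\phi(\rho,\theta)=\big(\rho/a'(\theta),\ a(\theta)+j\pi\big).
\end{equation}
Here $j$ is an integer, and $a$ is the odd analytic diffeomorphism of $\RR$ defined by $\tan a(\theta)=\lambda^{-2}\tan\theta$ and $a(0)=0$.

Replace each point of $\cP$ by the circle $\rho=0$. Glue to the resulting surface a second copy, with the opposite orientation and with coordinate $-\rho$. Formula \eqref{blowup} is analytic for both signs of $\rho$ and preserves $d\rho\wedge d\theta$. We obtain a real-analytic area-preserving diffeomorphism of a closed connected oriented surface. The added circles consist of saddles of exponent $2\log\lambda$ and connections between them. On their complement the map consists of two copies of $\phi$. So the area, once normalized, has maximal entropy $\log\lambda$.

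For the second assertion let $n\ge1$. Take a hyperbolic automorphism of the torus with positive eigenvalues and at least $2n$ fixed points, and blow up $2n$ of them. In \eqref{blowup} we then have $j=0$. Since $a$ is odd, the map $(\rho,\theta)\mapsto(-\rho,-\theta)$ commutes with \eqref{blowup}, and it preserves $d\rho\wedge d\theta$. Use it to glue the $2n$ circles in pairs. The result is a real-analytic area-preserving diffeomorphism of the closed oriented surface of genus $n+1$. Outside $n$ circles that carry no entropy, it is conjugate to the automorphism with $2n$ points removed. Hence the area is Bernoulli and is the unique MME.
\end{proof}

\section{Appendix}
The two elementary lemmas below hold for any $C^\infty$ diffeomorphism $f$ of $M$ with $\|Df\|\le L$, where $L\ge2$.

\begin{Lemma}\label{zero}
Suppose that $f$ has an ergodic measure $\nu$ whose largest exponent is zero. For every $\varepsilon>0$ there is $c>0$ such that, for infinitely many $n$, there is a ball of radius $ce^{-\varepsilon n}$ on which $\|Df^n\|\le e^{\varepsilon n}$.
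\end{Lemma}
\begin{proof}
Choose $k$ such that $\varphi=\log^+\|Df^k\|$ satisfies $\int\varphi\,d\nu<\varepsilon k/2$. By the ergodic theorem for $f^k$, there is a point $x$ with $\sum_{i<l}\varphi(f^{ik}x)\le\varepsilon kl/2$ for all large $l$. Choose $c$ so that $\varphi$ varies by at most $\varepsilon k/2$ on balls of radius $c$.

Let $B$ be the ball with center $x$ and radius $ce^{-\varepsilon kl}$. Since $\varphi\ge0$, induction on $j\le l$ shows that
$$\|Df^{jk}\|\le\exp\sum_{i<j}\big(\varphi(f^{ik}x)+\varepsilon k/2\big)\le e^{\varepsilon kl}\quad\text{on }B,$$
and that $f^{jk}(B)$ lies within distance $c$ of $f^{jk}x$. Take $n=kl$.
\end{proof}

\begin{Lemma}\label{reparam}
For each $r\ge2$ there is $C_r\ge1$ with the following property. For every $p\ge1$ there is $\varepsilon\in(0,1]$ such that, if $\|\sigma\|_r\le\varepsilon$, then $\|f^p\circ\sigma(a\,\cdot)\|_r\le\varepsilon$ in each of the following cases:
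\begin{itemize}
\item $a=(2L^p)^{-1}$;
\item $a=(4C_rL^p)^{-1/r}$ and the image of $f^p\circ\sigma$ has diameter at most $\varepsilon/(2C_r)$.
\end{itemize}
\end{Lemma}
\begin{proof}
By the Landau-Kolmogorov inequality, there is $C_r\ge1$ such that every curve $\zeta$ defined on $[-1,1]$ satisfies
$$\|\zeta\|_r\le C_r\big(\diam\zeta+\sup|\zeta^{(r)}|\big).$$
Extend $f^p$ to a tubular neighborhood of $M$ by the nearest point projection. For $1\le i\le r$, the chain rule gives $(f^p\circ\sigma)^{(i)}=Df^p\,\sigma^{(i)}+O(\varepsilon^2)$, with a constant depending only on $f$, $p$ and $r$. So $\|f^p\circ\sigma\|_r\le2L^p\varepsilon$ if $\varepsilon$ is small. This proves the first case. In the second case, the curve $\zeta=f^p\circ\sigma(a\,\cdot)$ satisfies $\sup|\zeta^{(r)}|\le2L^p\varepsilon a^r=\varepsilon/(2C_r)$, and the displayed inequality concludes the proof.
\end{proof}

\begin{thebibliography}{DLVY20}
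\small
\bibitem[BLW96]{BLW96} A. Banyaga, R. de la Llave and C. E. Wayne, Cohomology equations near hyperbolic points and geometric versions of Sternberg linearization theorem, \emph{J. Geom. Anal.} 6 (1996).
\bibitem[BP07]{BP07} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.
\bibitem[BRH17]{BRH17} A. Brown and F. Rodriguez Hertz, Measure rigidity for random dynamics on surfaces and related skew products, \emph{J. Amer. Math. Soc.} 30 (2017).
\bibitem[Bur24]{Bur24} D. Burguet, Maximal measure and entropic continuity of Lyapunov exponents for $C^r$ surface diffeomorphisms with large entropy, \emph{Ann. Henri Poincar\'e} 25 (2024).
\bibitem[BLY25]{BLY25} D. Burguet, C. Luo and D. Yang, Effective SPR property for surface diffeomorphisms and three-dimensional vector fields, arXiv:2512.03515.
\bibitem[BCL26]{BCL26} J. Buzzi, S. Crovisier, Y. Lima, C. Luo and D. Yang, Symbolic dynamics for non-uniformly hyperbolic flows, arXiv:2608.14095.
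\bibitem[BCS22]{BCS22} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, \emph{Ann. of Math.} 195 (2022).
\bibitem[BCS25]{BCS25} J. Buzzi, S. Crovisier and O. Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, arXiv:2501.07455.
\bibitem[BS03]{BS03} J. Buzzi and O. Sarig, Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps, \emph{Ergodic Theory Dynam. Systems} 23 (2003).
\bibitem[Cam63]{Cam63} S. Campanato, Propriet\`a di h\"olderianit\`a di alcune classi di funzioni, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
\bibitem[CD20]{CD20} S. Cantat and C. Dupont, Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem[DLVY20]{DLVY20} J. De Simoi, M. Leguil, K. Vinhage and Y. Yang, Entropy rigidity for 3D conservative Anosov flows and dispersing billiards, \emph{Geom. Funct. Anal.} 30 (2020).
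\bibitem[DKR24]{DKR24} D. Dolgopyat, A. Kanigowski and F. Rodriguez Hertz, Exponential mixing implies Bernoulli, \emph{Ann. of Math.} 199 (2024).
\bibitem[FLP79]{FLP79} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).
\bibitem[FT21]{FT21} S. Filip and V. Tosatti, Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics, \emph{Amer. J. Math.} 143 (2021).
\bibitem[Fou01]{Fou01} P. Foulon, Entropy rigidity of Anosov flows in dimension three, \emph{Ergodic Theory Dynam. Systems} 21 (2001).
\bibitem[GK82]{GK82} M. Gerber and A. Katok, Smooth models of Thurston's pseudo-Anosov maps, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982).
\bibitem[Gog26]{Gog26} A. Gogolev, Higher-order asymptotic formulae for periodic orbits of 3-dimensional volume-preserving Anosov flows and the Foulon conjecture, arXiv:2610.31823.
\bibitem[Kat82]{Kat82} A. Katok, Entropy and closed geodesics, \emph{Ergodic Theory Dynam. Systems} 2 (1982).
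\bibitem[KLN15]{KLN15} A. Koropecki, P. Le Calvez and M. Nassiri, Prime ends rotation numbers and periodic points, \emph{Duke Math. J.} 164 (2015).
\bibitem[LY85]{LY85} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I, \emph{Ann. of Math.} 122 (1985).
\bibitem[LL26]{LL26} M. Li and X. Liu, Thermodynamic formalism for singular flows, arXiv:2604.26936.
\bibitem[dlL87]{dlL87} J. M. Marco and R. Moriy\'on (Part I), R. de la Llave (Part II), Invariants for smooth conjugacy of hyperbolic dynamical systems, \emph{Comm. Math. Phys.} 109 (1987).
\bibitem[LMM86]{LMM86} R. de la Llave, J. M. Marco and R. Moriy\'on, Canonical perturbation theory of Anosov systems and regularity results for the Livsic cohomology equation, \emph{Ann. of Math.} 123 (1986).
\bibitem[Mat81]{Mat81} J. Mather, Invariant subsets for area preserving homeomorphisms of surfaces, in \emph{Mathematical analysis and applications, Part B}, Adv. Math. Suppl. Stud. 7B, Academic Press, 1981.
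\bibitem[New89]{New89} S. Newhouse, Continuity properties of entropy, \emph{Ann. of Math.} 129 (1989).
\bibitem[OC22]{OC22} F. Oliveira and G. Contreras, No elliptic points from fixed prime ends, arXiv:2205.14768.
\bibitem[Pes77]{Pes77} Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, \emph{Russian Math. Surveys} 32 (1977).
\bibitem[Sar11]{Sar11} O. Sarig, Bernoulli equilibrium states for surface diffeomorphisms, \emph{J. Mod. Dyn.} 5 (2011).
\bibitem[Sar13]{Sar13} O. Sarig, Symbolic dynamics for surface diffeomorphisms with positive entropy, \emph{J. Amer. Math. Soc.} 26 (2013).
\bibitem[Yom87]{Yom87} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).
\bibitem[Zan25]{Zan25} Y. Zang, Measures of maximal entropy for $C^\infty$ three-dimensional flows, arXiv:2503.21183.
\bibitem[Zdu90]{Zdu90} A. Zdunik, Parabolic orbifolds and the dimension of the maximal measure for rational maps, \emph{Invent. Math.} 99 (1990).
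\end{thebibliography}

\end{document}
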